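\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ot}{\otimes}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[A Noether bound for reductive groups]{A Noether bound for reductive groups in symmetric tensor categories}
\author{Claude}
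\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degrees of generators of rings of invariants, a problem going back to C.~Jordan, D.~Hilbert and E.~Noether. Let $G$ be a complex reductive group, and let $W$ be a representation whose weights have length at most $d$. We prove that $S(W)^G$ is generated in degree $O((d\log d)^{\dim G})$, with a constant depending only on $G$. This halves the exponent in Derksen's bound and removes its dependence on $\dim W$. The same bound holds in every symmetric tensor category over $\CC$. For systems of binary forms of degree at most $d$ we obtain the explicit bound $(14d\log_2 7d)^3$, in place of Jordan's $d^6$.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{Noether number} $\beta(G,W)$ of a finite dimensional representation $W$ of a complex reductive group $G$ is the least $N$ such that $S(W)^G$ is generated in degree at most $N$. Fix a maximal torus $T\subset G$ and a Weyl-invariant Euclidean norm on the real span of its characters. We let $\beta_G(d)$ denote the supremum of $\beta(G,W)$ over all $W$ whose weights have length at most $d$.

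For finite groups, Noether \cite{N} showed that $\beta(G,W)\leq |G|$. For systems of binary forms of degree at most $d$, Jordan \cite{J} obtained the bound $d^6$ in the 1870s; see \cite{KW} for a modern account. Popov \cite{Po} gave the first explicit bound for semisimple groups, and Wehlau \cite{W} treated tori. Derksen \cite{D} then proved that $\beta(G,W)\leq\max(2,\frac38 s\sigma^2)$, where $s$ is the Krull dimension of $S(W)^G$ and $\sigma$ is the degree needed to cut out the null cone. For fixed $G$, his estimate $\sigma=O(d^{\dim G})$ yields
$$\beta(G,W)=O(s\, d^{\,2\dim G}).$$
To our knowledge, the bounds of Jordan and Derksen are the best known for binary forms and for general reductive groups, respectively; see \cite{DK}, Chapter 4.

The order of a finite group is the dimension of its space of matrix coefficients. For a reductive group, the matrix coefficients of the representations with weights of length at most $d$ span a space whose dimension is of order $d^{\dim G}$. One may therefore ask whether Noether's theorem persists, with $d^{\dim G}$ in place of $|G|$ and with no dependence on $\dim W$. Our first main result says that it does, up to a power of $\log d$.

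\begin{theorem}\label{main}
For every complex reductive group $G$ there is a constant $C$ such that
$$\beta_G(d)\leq C\,(d\log d)^{\dim G}\qquad\text{for all } d\geq 2.$$
\end{theorem}

For $G=SL_2$ the constant can be made explicit, as we show in Section 5.

\begin{theorem}\label{binary}
The covariants of any system of binary forms of degree at most $d$ are generated by those for which degree plus order is at most $(14\,d\log_2 7d)^3$. The same number bounds the degrees of generators of the invariants.
\end{theorem}

This is smaller than $d^6$ for all $d\geq140$.

Our extension to symmetric tensor categories follows the principle used by Bapat and Jordan \cite{BJ} for lower central series: a construction built from tensor powers is governed by Schur functors, so it may be examined in whichever symmetric tensor category is convenient. In Section 3 we reduce the problem to multilinear invariants, and $\dim W$ disappears. In Section 4 we combine the identities of an even and an odd vector space. This disposes of any invariant that is a long product of small matrices.

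Our second main result, proved in Section 6, shows that such products span all invariants.

\begin{theorem}\label{narrowthm}
Let $G$ be connected. There is a constant $C$ with the following property. Let $2\leq d\leq N$, and let $V_1,\ldots,V_N$ be irreducible representations with weights of length at most $d$. Then $(V_1\ot\cdots\ot V_N)^G$ is spanned by invariants $v$ for which the factors can be ordered so that, for every $i$, the action of $G$ on the first $i$ factors generates from $v$ a representation with weights of length at most $C(d+\log N)\log N$.
\end{theorem}

For a torus, this is a weak form of the Steinitz rearrangement lemma. In general there are no vectors to rearrange, since the tensor factors may be entangled, and we use instead a positivity argument on a maximal compact subgroup. In Section 7 we deduce Theorem \ref{main} and the following consequences.

\begin{corollary}\label{catcor}
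The bound of Theorem \ref{main} holds, with the same constant, for representations of $G$ in any symmetric tensor category over $\CC$. In particular it holds for the invariants of $S(W_0)\ot\Lambda(W_1)$, whenever the weights of $W_0$ and $W_1$ have length at most $d$.
\end{corollary}

\begin{corollary}\label{covcor}
Let $G$ be connected, with maximal unipotent subgroup $U$. If the weights of $W$ have length at most $d\geq2$, then $S(W)^U$ is generated in degree $O((d\log d)^{\dim G})$, with a constant depending only on $G$.
\end{corollary}

For example, the invariants and covariants of any system of forms of degree at most $d$ in $n$ variables are generated in degree $O_n((d\log d)^{n^2-1})$. For comparison, a standard argument gives a lower bound.

\begin{proposition}\label{lower}
Let $G$ be connected. There is $c>0$ such that $\beta_G(d)\geq c\,d^{\,\rk G}$ for all large $d$.
\end{proposition}

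Thus the exponent in Theorem \ref{main} is optimal for tori. We do not determine the optimal exponent for other connected groups; it lies between $\rk G$ and $\dim G$. Section 8 discusses this gap.

\subsection*{Acknowledgments}
Several ideas below are borrowed. Lemma \ref{razlemma} and its proof are due to Razmyslov \cite{R}, and rest on the description of trace identities in \cite{R,P}. Our plan of confining partial sums and then applying the pigeonhole principle is modelled on the use of the Steinitz lemma in integer programming \cite{EW}. The test function in Lemma \ref{kernel} is of the kind used by Yudin \cite{Y} and by Cohn and Elkies \cite{CE} in linear programming bounds. Proposition \ref{lower} follows the method of Derksen and Makam \cite{DM}. Transfer of degree bounds from symmetric to exterior algebras appears, for finite groups, in work of Gandini \cite{Ga}.

\section{Preliminaries}
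In this section we fix a length function on irreducible representations and introduce the projectors used later. A connected reductive group has a finite cover of the form $G_{sc}\times Z$, where $G_{sc}$ is semisimple and simply connected and $Z=(\CC^\times)^k$. Passing to this cover changes neither invariants nor lengths of weights. In Sections 2, 4, 5 and 6 we assume that $G=G_{sc}\times Z$, and that $m:=\dim G$ is positive.

Let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, and write $V_\lambda^*=V_{\lambda^*}$. All weights of $V_\lambda$ have length at most $|\lambda|$. Let $2\rho^\vee$ be the sum of the positive coroots.

\begin{definition}
For a dominant weight $\lambda=(\lambda',z_1,\ldots,z_k)$ of $G_{sc}\times Z$, we set
$$\ell(\lambda):=\langle\lambda',2\rho^\vee\rangle+|z_1|+\cdots+|z_k|.$$
\end{definition}

For $G=SL_2$, the representation $S^j\CC^2$ has $\ell=j$.

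\begin{lemma}\label{length}
There is a constant $c_0\geq1$, depending only on $G$ and the norm, such that:
\begin{enumerate}
\item $\ell(\lambda^*)=\ell(\lambda)$, and $c_0^{-1}|\lambda|\leq\ell(\lambda)\leq c_0|\lambda|$.
\item If $V_\nu\subset V_\lambda\ot V_\mu$, then $\ell(\nu)\leq\ell(\lambda)+\ell(\mu)$.
\item Each $V_\lambda$ embeds in a product $\bigotimes_i V_{\omega_i}$ with $\sum_i\ell(\omega_i)=\ell(\lambda)$, where $1\leq\ell(\omega_i)\leq c_0$ and $|\omega_i|\leq c_0$.
\item $\sum_{\ell(\lambda)\leq J}(\dim V_\lambda)^2\leq c_0J^m$ for all $J\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The weight $2\rho^\vee$ is fixed by $-w_0$ and is positive on fundamental weights, which gives (1). It is also positive on positive roots, which gives (2). For (3), write $\lambda$ as a sum of fundamental weights and of $|z_i|$ copies of the $i$th coordinate character of $Z$ or its inverse, and take the Cartan component. For (4), there are $O(J^{\rk G})$ terms, and each is $O(J^{m-\rk G})$ by the Weyl dimension formula.
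\end{proof}

Let $(V_a)_{a\in I}$ be a finite family of irreducible representations. For $A\subset I$, put $H_A:=\bigotimes_{a\in A}V_a$ and $A^c:=I\setminus A$. Let $g_A$ be the operator on $H_I$ which applies $g$ to the factors in $A$ and the identity to the others. We denote by $Q_A^\lambda$ the projector onto the $V_\lambda$-isotypic component of this action, and set
$$Q_A^{\leq L}:=\sum_{\ell(\lambda)\leq L}Q_A^\lambda.$$
Fix a maximal compact subgroup $K\subset G$ and $K$-invariant Hermitian forms on the $V_a$. All these projectors are then orthogonal.

\begin{lemma}\label{proj}
\begin{enumerate}
\item The projectors $Q_A^\lambda$ preserve $H_I^G$. If $A$ and $B$ are nested or disjoint, then $Q_A^\lambda$ and $Q_B^\mu$ commute.
\item If $f\in H_I^G$, then $Q_A^\lambda f=Q_{A^c}^{\lambda^*}f$.
\item Let $A$ and $B$ be disjoint, and let $v$ be fixed by $Q_B^{\leq L'}$. If $v$ is fixed by $Q_A^{\leq L}$, then it is fixed by $Q_{A\cup B}^{\leq L+L'}$. If $v$ is fixed by $Q_{A\cup B}^{\leq L}$, then it is fixed by $Q_A^{\leq L+L'}$.
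\end{enumerate}
\end{lemma}
\begin{proof}
The projector $Q_A^\lambda$ commutes with $g_B$ when $B\supset A$ or $B\cap A=\emptyset$. This gives (1), and (2) is Schur's lemma. For (3), the product $Q_A^\lambda Q_B^\mu Q_{A\cup B}^\nu$ vanishes unless $V_\nu\subset V_\lambda\ot V_\mu$, or equivalently $V_\lambda\subset V_\nu\ot V_\mu^*$. Now apply Lemma \ref{length}.
\end{proof}

\section{Invariants in symmetric tensor categories}
Here $G$ is any complex reductive group, and $\cC$ is a $\CC$-linear symmetric tensor category.

\begin{definition}
A \emph{representation of $G$ in $\cC$} is a finite sum $W=\bigoplus_iV_i\ot M_i$, where each $V_i$ is an irreducible representation of $G$ and $M_i\in\cC$. Its weights are those of the $V_i$. We put
$$(W^{\ot N})^G:=\bigoplus_{i_1,\ldots,i_N}(V_{i_1}\ot\cdots\ot V_{i_N})^G\ot M_{i_1}\ot\cdots\ot M_{i_N},$$
and let $S^N(W)^G$ be the coinvariants of $S_N$ on this object. We say that $S(W)^G$ is \emph{generated in degree at most $b$} if for all $N>b$ the multiplication
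$$\bigoplus_{0<k<N}S^k(W)^G\ot S^{N-k}(W)^G\longrightarrow S^N(W)^G$$
is an epimorphism.
\end{definition}

\begin{example}
For $\cC=\Vect$ this is the usual notion. In super vector spaces, a representation is a pair $(W_0,W_1)$ of ordinary ones, and $S(W)=S(W_0)\ot\Lambda(W_1)$.
\end{example}

\begin{definition}
An element of $H_I^G$ is \emph{decomposable} if it lies in
$$\sum_{\emptyset\neq A\subsetneq I}H_A^G\ot H_{A^c}^G.$$
\end{definition}

The implication from (3) to (2) below is the form which the transfer principle of \cite{BJ}, Section 4, takes for invariants.

\begin{proposition}\label{transfer}
For $d>0$ and $b\geq1$, the following are equivalent.
\begin{enumerate}
\item For every family $(V_a)_{a\in I}$ of more than $b$ irreducible representations with weights of length at most $d$, all elements of $H_I^G$ are decomposable.
\item For every $\cC$, and every representation $W$ in $\cC$ with weights of length at most $d$, the algebra $S(W)^G$ is generated in degree at most $b$.
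\item $\beta_G(d)\leq b$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (1), and let $N>b$. Tensor the surjections in (1) with the objects $M_{i_1}\ot\cdots\ot M_{i_N}$ and add them. We obtain an epimorphism
$$\bigoplus_{\emptyset\neq A\subsetneq\{1,\ldots,N\}}(W^{\ot A})^G\ot(W^{\ot A^c})^G\longrightarrow(W^{\ot N})^G.$$
Its composite with the projection to $S^N(W)^G$ factors through the multiplication, so (2) holds. Clearly (2) implies (3). Finally, assume (3) and take $W=\bigoplus_{a\in I}V_a$. The algebra $S(W)^G$ is multigraded, and its component of degree $(1,\ldots,1)$ is $H_I^G$. This gives (1).
\end{proof}

\section{From even to odd vector spaces}
The following identity is the source of all our decompositions. We include its short proof.

\begin{lemma}[\cite{R}]\label{razlemma}
Let $R$ be a commutative $\CC$-algebra, let $p=n^2$, and let $x_1,\ldots,x_p$ be $n\times n$ matrices over $R$. Then $x_1\cdots x_p$ is a $\CC$-linear combination of expressions
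$$\tr(y_1)\cdots\tr(y_k)\,y_0,\qquad k\geq1,$$
where $y_0,\ldots,y_k$ are words which together contain each $x_i$ exactly once, and $y_1,\ldots,y_k$ are nonempty.
\end{lemma}
\begin{proof}
Let $x_0$ be one more matrix. For a permutation $\pi$ of $\{0,\ldots,p\}$, let $\tr_\pi$ be the product of $\tr(x_{i_1}\cdots x_{i_l})$ over the cycles $(i_1\ldots i_l)$ of $\pi$. Extend this notation linearly to $\CC S_{p+1}$. Up to replacing $\pi$ by its inverse, $\tr_\pi$ is the trace of $\pi\circ(x_0\ot\cdots\ot x_p)$ on $(R^n)^{\ot p+1}$.

Let $\mathfrak a_+$ and $\mathfrak a_-$ be the ideals of $\CC S_{p+1}$ which annihilate the $(p+1)$st tensor powers of $\CC^{n|0}$ and $\CC^{0|n}$. They correspond to the Young diagrams with more than $n$ rows and more than $n$ columns, respectively. Both are stable under inversion, and the automorphism $\pi\mapsto\overline\pi:=\sgn(\pi)\pi$ exchanges them. We have $\tr_a=0$ for $a\in\mathfrak a_+$.

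No diagram with $n^2+1$ boxes fits in an $n\times n$ square, so $\mathfrak a_++\mathfrak a_-=\CC S_{p+1}$. Write the cycle $\gamma=(0\,1\ldots p)$ as $a_++a_-$ with $a_\pm\in\mathfrak a_\pm$, and put
$$a:=a_++\sgn(\gamma)\,\overline{a_-}\in\mathfrak a_+.$$
All $(p+1)$-cycles have the same sign, so each has the same coefficient in $a$ as in $\gamma$. The identity $\tr_a=0$ therefore expresses $\tr(x_0x_1\cdots x_p)$ through terms $\tr(y_1)\cdots\tr(y_k)\tr(x_0y_0)$ with $k\geq1$. Since $x_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{definition}
An invariant $v\in H_I^G$ is \emph{$J$-narrow} if $I$ has a total order such that $Q_A^{\leq J}v=v$ for every initial segment $A$.
\end{definition}

\begin{proposition}\label{pigeon}
If $|I|>1+\sum_{\ell(\lambda)\leq J}(\dim V_\lambda)^2$, then every $J$-narrow invariant in $H_I^G$ is decomposable.
\end{proposition}
\begin{proof}
Identify $I$, with the given order, with $\{1,\ldots,N\}$. Decompose the products $V_1\ot\cdots\ot V_i$ into irreducibles, one factor at a time. We find that $v$ is a linear combination of composites
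$$\CC=V_{\lambda_N}\to V_{\lambda_{N-1}}\ot V_N\to V_{\lambda_{N-2}}\ot V_{N-1}\ot V_N\to\cdots\to V_1\ot\cdots\ot V_N$$
of equivariant maps $t_i:V_{\lambda_i}\to V_{\lambda_{i-1}}\ot V_i$, where $\lambda_0=\lambda_N=0$ and $\ell(\lambda_i)\leq J$ for all $i$. We may assume that $v$ is one such composite.

Let $R=S(V_1\oplus\cdots\oplus V_N)$. Regard $t_i$ as an invariant element of $\Hom(V_{\lambda_i},V_{\lambda_{i-1}})\ot R$, that is, as a matrix with entries in $V_i\subset R$. Then $v$ is the $1\times1$ matrix $t_1\cdots t_N$.

By hypothesis some weight $\lambda$ occurs at least $n^2+1$ times among $\lambda_1,\ldots,\lambda_{N-1}$, where $n=\dim V_\lambda$. Cutting the product at $n^2+1$ such places gives
$$v=u\,x_1\cdots x_{n^2}\,w,\qquad x_j\in(\End(V_\lambda)\ot R)^G,$$
where $u$, $w$ and each $x_j$ are nonempty products of the $t_i$. By Lemma \ref{razlemma}, $v$ is a linear combination of terms
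$$\tr(y_1)\cdot\bigl(\tr(y_2)\cdots\tr(y_k)\,u\,y_0\,w\bigr).$$
Let $A$ be the set of $i$ for which $t_i$ occurs in $y_1$. It is nonempty and does not contain $1$. The first factor lies in $H_A^G$ and the second in $H_{A^c}^G$.
\end{proof}

\section{Binary forms}
Now let $G=SL_2$ and $V_a=S^{d_a}\CC^2$, with $d_a\leq d$ for $a=1,\ldots,N$. In this case narrow invariants can be found by drawing pictures.

Let $\Gamma$ be a multigraph without loops on $\{1,\ldots,N\}$, in which the vertex $a$ has valence $d_a$. Orient its edges, place the tensor $e_1\ot e_2-e_2\ot e_1$ on each edge, and project to $S^{d_a}\CC^2$ at each vertex. This yields an invariant $v_\Gamma$. Put the vertices on a circle and draw the edges as chords. By a classical theorem of Kempe \cite{K} (see also \cite{HMSV}), the $v_\Gamma$ for which no two chords cross span all invariants.

Suppose that exactly $e$ edges join $A$ to $A^c$. Then $v_\Gamma\in E\ot H_{A^c}$, where $E$ is the image of an equivariant map $(\CC^2)^{\ot e}\to H_A$. Hence $Q_A^{\leq e}v_\Gamma=v_\Gamma$.

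\begin{lemma}\label{cutwidth}
The vertices of a noncrossing multigraph on $N\geq1$ points, with all valences at most $d$, can be ordered so that at most $3d\log_2N$ edges leave each initial segment.
\end{lemma}
\begin{proof}
We use induction on $N$, the cases $N\leq2$ being clear. Place the points at the vertices of a regular $N$-gon, and complete the chords to a triangulation. Choose a closed triangle containing the centre. Deleting its three vertices leaves three arcs, possibly empty, each with at most $N/2$ points. No edge joins two different arcs.

List the three vertices first, and then the arcs one after another, each ordered by induction. An edge leaving an initial segment either meets one of the three vertices or lies in the one arc which the segment splits. There are thus at most $3d$ such edges if no arc is split, and at most $3d+3d\log_2(N/2)$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{binary}]
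Covariants are the invariants of the system enlarged by one linear form, and their degree plus order is the total degree in the enlarged system. So by Proposition \ref{transfer} it suffices to bound $N$, assuming that some multilinear invariant of degree $N$ is not decomposable.

By Lemma \ref{cutwidth}, the invariants are spanned by $J$-narrow ones, with $J=\lfloor3d\log_2N\rfloor$. Proposition \ref{pigeon} gives
$$N\leq1+\sum_{n=1}^{J+1}n^2\leq\tfrac13(3d\log_2N+2)^3.$$
Put $x=N^{1/3}$ and $a=7d$. We may assume $x\geq4$. As $3^{1/3}>1.44$, we have
$$x\leq6.25\,d\log_2x+1.5\leq a\log_2x.$$
The function $x/\log_2x$ is increasing for $x\geq4$. Its value at $2a\log_2a$ exceeds $a$, because $2\log_2a<a$. Hence $x<2a\log_2a=14\,d\log_27d$.
\end{proof}

\section{Narrow invariants of an arbitrary group}
The proof of Theorem \ref{narrowthm} has three steps. We show that a random half of the tensor factors has a component of small highest weight, with a probability that is only polynomially small. We then extend this to a block of factors inside a larger product. Finally we halve repeatedly.

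\subsection*{Notational conventions}
We give $K$ the bi-invariant Riemannian metric dual to our norm on weights, and the Haar measure of total mass one. The closed ball of radius $r$ about the identity is $B(r)=\{\exp\xi:|\xi|\leq r\}$. The eigenvalues of $\xi\in\operatorname{Lie}K$ on $V_\lambda$ have the form $i\theta$, with $|\theta|\leq|\lambda||\xi|$. The Laplace operator $\Delta$ acts on the matrix coefficients of $V_\lambda$ by $-q_\lambda$, where
$$q_\lambda=|\lambda+\rho|^2-|\rho|^2\geq|\lambda|^2.$$
For a class function $\psi$ on $K$, the operator $\int_K\psi(g)g\,dg$ acts on $V_\lambda$ by a scalar, which we denote by $\hat\psi(\lambda)$. All constants depend only on $G$ and the norm.

\begin{lemma}\label{kernel}
There are constants $0<r_0\leq1$ and $\kappa\geq1$ such that, for each $0<r\leq r_0$, some continuous class function $\psi$ satisfies:
\begin{enumerate}
\item $\psi\geq0$, and $\psi$ vanishes outside $B(r)$.
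\item $\int_{B(\varepsilon r)}\psi\geq\kappa^{-1}\varepsilon^m$ for $0<\varepsilon\leq1$.
\item $\hat\psi(\lambda)$ is real and at most $1$ for all $\lambda$, and $\hat\psi(\lambda)\leq0$ if $|\lambda|\geq\kappa/r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $r_0\leq1$ smaller than the injectivity radius. On $B(r_0)$ the function $u(\exp\xi)=|\xi|^2$ is smooth. It satisfies $|\nabla u|^2=4u$, and $|\Delta u|\leq c$ for some constant $c$. Put $s=1-4u/r^2$ on $B(r/2)$. Let $h$ be the multiple of $s^3$ with integral one, extended by zero to $K$. It is a nonnegative class function of class $C^2$, with $h(g^{-1})=h(g)$. On $B(r/2)$ we have
$$\Delta(s^3)=6s|\nabla s|^2+3s^2\Delta s\geq r^{-2}s\,\bigl(96(1-s)-12cs\bigr).$$
Choose a constant $c'$ such that $96(1-s)-12cs+c's^2\geq0$ for all real $s$, and put $\Lambda=2c'/r^2$. Then $h+\Lambda^{-1}\Delta h\geq h/2$ everywhere. We define
$$\psi:=(h+\Lambda^{-1}\Delta h)*h.$$
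It is supported in $B(r)$, and $\psi\geq\frac12h*h\geq0$. This proves (1).

The integral of $h*h$ over $B(\varepsilon r)$ is the probability that two independent points with density $h$ are at distance at most $\varepsilon r$. We can partition $B(r/2)$ into at most $c''\varepsilon^{-m}$ Borel sets of diameter at most $\varepsilon r$, with $c''$ independent of $r$ and $\varepsilon$. By the Cauchy--Schwarz inequality, the two points fall in the same set with probability at least $\varepsilon^m/c''$. This proves (2) for $\kappa\geq2c''$.

Finally, $\hat h(\lambda)$ is real, $|\hat h(\lambda)|\leq1$, and $\hat\psi(\lambda)=(1-q_\lambda/\Lambda)\hat h(\lambda)^2$. This proves (3) for $\kappa^2\geq2c'$.
\end{proof}

\begin{proposition}\label{randomhalf}
There is a constant $c_1$ with the following property. Let $(V_a)_{a\in I}$ be a nonempty family of irreducible representations with weights of length at most $d\geq1$, and let $f\in H_I^G$ be a unit vector. For a uniformly random subset $A\subset I$,
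$$\EE\,\bigl\|Q_A^{\leq c_1d}f\bigr\|^2\geq c_1^{-1}|I|^{-m/2}.$$
\end{proposition}
\begin{proof}
Consider the function
$$\Phi(g):=\EE\,\langle g_Af,f\rangle=\Bigl\langle\bigotimes_{a\in I}\frac{1+g}{2}\,f,\ f\Bigr\rangle$$
on $K$. Let $g=\exp\xi$, and choose an orthonormal basis of eigenvectors for $\xi$ in each $V_a$. Expand $f=\sum_ef_e\,e$ in the product basis, and let $i\theta_a(e)$ be the eigenvalue of $\xi$ on the $a$th factor of $e$. As $f$ is invariant, $f_e\neq0$ implies $\sum_a\theta_a(e)=0$. Since $\frac12(1+e^{i\theta})=e^{i\theta/2}\cos(\theta/2)$, the phases cancel, and
$$\Phi(\exp\xi)=\sum_e|f_e|^2\prod_{a\in I}\cos\frac{\theta_a(e)}2.$$
In particular $\Phi$ is real. Put $r=r_0/d$. For $|\xi|\leq r$ we have $|\theta_a(e)|\leq1$, so $\Phi\geq0$ on $B(r)$. For $|\xi|\leq r|I|^{-1/2}$ each product is at least $1-\frac18\sum_a\theta_a(e)^2\geq\frac78$. With $\psi$ as in Lemma \ref{kernel}, it follows that
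$$\int_K\psi\,\Phi\geq\tfrac78\,\kappa^{-1}|I|^{-m/2}.$$
On the other hand, by part (3) of that lemma,
$$\int_K\psi\,\Phi=\EE\sum_\lambda\hat\psi(\lambda)\,\|Q_A^\lambda f\|^2\leq\EE\sum_{|\lambda|<\kappa d/r_0}\|Q_A^\lambda f\|^2.$$
By Lemma \ref{length}(1), we may take $c_1=2c_0\kappa/r_0$.
\end{proof}

We next split a block $B$ of factors which need not be invariant by itself. To do so, we replace its complement by many small factors.

\begin{lemma}\label{halving}
There is a constant $c_2\geq2$ with the following property. Let $2\leq d\leq N$, let $I=\{1,\ldots,N\}$, and suppose that the $V_a$ have weights of length at most $d$. Put $L=c_2(d+\log N)$. Let $B\subset I$ with $|B|\geq c_2\log N$, and let $f\in H_I^G$ be a nonzero vector fixed by $Q_B^{\leq L}$. Then there is a partition $B=B'\sqcup B''$, with $|B'|,|B''|\leq\frac34|B|$, such that
$$Q_{B'}^{\leq L}Q_{B''}^{\leq L}f\neq0.$$
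\end{lemma}
\begin{proof}
By Lemma \ref{proj}(2), there is $\lambda$ with $\ell(\lambda)\leq L$ and $Q_{B^c}^\lambda f\neq0$. So some equivariant map $H_{B^c}\to V_\lambda$ does not kill $f$, when applied to the factors in $B^c$. Compose it with an embedding $V_\lambda\to\bigotimes_{i\in D}V_{\omega_i}$ as in Lemma \ref{length}(3). We obtain from $f$ a nonzero invariant $\tilde f\in H_B\ot H_D$. The map $f\mapsto\tilde f$ commutes with all operators on $H_B$, so it suffices to prove the conclusion for $\tilde f$. We rescale $\tilde f$ to be a unit vector.

The new index set $\tilde I=B\sqcup D$ has at most $N+L\leq3c_2N$ elements, and all its factors have weights of length at most $c_0d$. For $A\subset\tilde I$, put
$$B'=A\cap B,\quad B''=B\setminus A,\quad D'=A\cap D,\quad D''=D\setminus A.$$
Call $A$ \emph{balanced} if $|B'|,|B''|\leq\frac34|B|$, and if the sums of $\ell(\omega_i)$ over $D'$ and over $D''$ are both at most $\frac34L$. We have $\sum_{i\in D}\ell(\omega_i)\leq L$ and $\sum_{i\in D}\ell(\omega_i)^2\leq c_0L$. By Hoeffding's inequality \cite{H}, a uniformly random $A$ fails to be balanced with probability at most
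$$2e^{-|B|/8}+2e^{-L/(8c_0)}\leq4N^{-c_2/(8c_0)}.$$
Choose $c_2\geq4c_0c_1$ so large that this is less than $c_1^{-1}(3c_2N)^{-m/2}$ for all $N\geq2$. Then Proposition \ref{randomhalf} yields a balanced $A$ for which
$$f_1:=Q_A^{\leq L/4}\tilde f\neq0.$$

The vector $f_1$ is invariant, so it is also fixed by $Q_{\tilde I\setminus A}^{\leq L/4}$. The projectors $Q_{D'}^{\leq3L/4}$ and $Q_{D''}^{\leq3L/4}$ are the identity, by Lemma \ref{length}(2). Lemma \ref{proj}(3) now shows that $f_1$ is fixed by $Q_{B'}^{\leq L}$ and $Q_{B''}^{\leq L}$. These commute with $Q_A^{\leq L/4}$, so
$$0\neq f_1=Q_A^{\leq L/4}\,Q_{B'}^{\leq L}Q_{B''}^{\leq L}\tilde f.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{narrowthm}]
Keep the notation of Lemma \ref{halving}, and put
$$J:=L\log_{4/3}N+c_0c_2\,d\log N.$$
By Lemma \ref{length}(1), it suffices to show that the $J$-narrow invariants span $H_I^G$. So let $f\in H_I^G$ be nonzero; we find a $J$-narrow invariant which is not orthogonal to $f$.

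We build a binary tree $\mathcal T$ of subsets of $I$, in which the two children of a node form a partition of it. The projectors $Q_B^{\leq L}$ for $B\in\mathcal T$ commute, and we maintain the condition
$$f_{\mathcal T}:=\prod_{B\in\mathcal T}Q_B^{\leq L}\,f\neq0.$$
Start with the root $I$ alone. If a leaf $B$ has at least $c_2\log N$ elements, apply Lemma \ref{halving} to $B$ and $f_{\mathcal T}$, and attach $B'$ and $B''$ as its children. Sizes drop by a factor of at least $4/3$ at each level. The process therefore stops, with a tree of depth at most $\log_{4/3}N$ whose leaves have fewer than $c_2\log N$ elements.

Order the leaves from left to right, and order each leaf arbitrarily. An initial segment $A$ of the resulting order on $I$ is the disjoint union of at most $\log_{4/3}N$ nodes of $\mathcal T$ and a subset of one leaf. The vector $f_{\mathcal T}$ is fixed by $Q_B^{\leq L}$ for each of these nodes $B$, and each single factor has $\ell\leq c_0d$. By Lemma \ref{proj}(3), $f_{\mathcal T}$ is fixed by $Q_A^{\leq J}$. Thus $f_{\mathcal T}$ is $J$-narrow. As it is an orthogonal projection of $f$, we have $\langle f,f_{\mathcal T}\rangle=\|f_{\mathcal T}\|^2\neq0$.
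\end{proof}

\section{Applications of Theorem \ref{narrowthm} to the algebras $S(W)^G$}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Case 1: $G$ is connected.}

We may assume that $G=G_{sc}\times Z$ and $m\geq1$. Suppose that, for some family of $N$ irreducible representations with weights of length at most $d$, there is an invariant which is not decomposable. By Proposition \ref{transfer}, it suffices to show that $N=O((d\log d)^m)$, and we may assume $N\geq d$. Theorem \ref{narrowthm}, Proposition \ref{pigeon} and Lemma \ref{length}(4) give
$$N\leq C_1\bigl((d+\log N)\log N\bigr)^m.$$
The right side is $O(d^mN^{1/2})$, so $\log N=O(\log d)$. Substituting this back gives $N=O((d\log d)^m)$.

\textbf{Case 2: $G$ is arbitrary.}

Let $G^\circ$ be the identity component, let $F=G/G^\circ$, and let $b=\beta(G^\circ,W)$. The space $E=\bigoplus_{1\leq k\leq b}S^k(W)^{G^\circ}$ is a representation of $F$, and $S(E)^F$ surjects onto $S(W)^G$. By Noether's theorem \cite{N}, $S(E)^F$ is generated in degree at most $|F|$. Hence $\beta(G,W)\leq|F|\,b$, and Case 1 applies to $b$.
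\end{proof}

\begin{proof}[Proof of Corollary \ref{catcor}]
Combine Theorem \ref{main} with the implication from (3) to (2) in Proposition \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{covcor}]
The algebra $\CC[G/U]$ is generated by a finite dimensional representation $E$, which depends only on $G$. We have
$$S(W\oplus E)^G\twoheadrightarrow(S(W)\ot\CC[G/U])^G\cong S(W)^U,$$
and these maps preserve the degree in $W$. Apply Theorem \ref{main} to $W\oplus E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $r=\rk G$, which we may assume positive, and let $e_1,\ldots,e_r$ be a basis of the character lattice of $T$. For an integer $k\geq1$, let $W'$ be the representation of $T$ with weights
$$ke_1,\quad ke_2-e_1,\quad\ldots,\quad ke_r-e_{r-1},\quad-e_r.$$
The algebra $S(W')^T$ is generated by a single monomial, of degree $1+k+\cdots+k^r$. Let $W$ be the sum of the irreducible representations of $G$ having these as extreme weights. Its weights have length $O(k)$, and $S(W)^T$ surjects onto $S(W')^T$.

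A regular element $h\in\operatorname{Lie}T$ has a closed orbit $G/T$ in $\mathfrak g=\operatorname{Lie}G$. Evaluation at $h$ is therefore a surjection $S(W\oplus\mathfrak g^*)^G\to S(W)^T$, and it does not raise degrees. So $\beta(G,W\oplus\mathfrak g^*)\geq k^r$.
\end{proof}

\section{Open questions and conjectures}
The lower bound in Proposition \ref{lower} comes from the maximal torus. We know of no other source of large generators, which suggests:

\begin{conjecture}\label{rankconj}
For connected $G$, we have $\beta_G(d)=d^{\,\rk G+o(1)}$ as $d\to\infty$. In particular, the invariants of systems of binary forms of degree at most $d$ are generated in degree $d^{1+o(1)}$.
\end{conjecture}

In Proposition \ref{pigeon}, the number of weights $\lambda$ contributes $J^{\rk G}$, and the rest of the bound comes from the length $n^2$ in Lemma \ref{razlemma}. That length can be lowered slightly \cite{Go}, but by Kuzmin's theorem \cite{Ku} it cannot be brought below $n(n+1)/2$. A proof of Conjecture \ref{rankconj} along these lines would thus have to use a special property of the matrices $x_j$. One such property is that each component of $x_j$, in the decomposition of $\End(V_\lambda)$ into irreducibles, is again a covariant.

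The logarithm in Theorem \ref{main} comes from the depth of the tree $\mathcal T$. For a torus, the Steinitz lemma avoids it.

\begin{question}
Does Theorem \ref{narrowthm} hold with $Cd$ in place of $C(d+\log N)\log N$?
\end{question}

By Proposition \ref{pigeon}, a positive answer would give $\beta_G(d)=O(d^{\dim G})$.

\end{document}
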